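\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ii}{\mathbf{1}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}

\title[The number of phases of an inverse square chain]
{The number of phases of a one-dimensional system with inverse square interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

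\begin{abstract}
We study translation invariant spin chains with an arbitrary short range
interaction and a two-body tail asymptotically bounded by $\la/r^2$, with no
assumption on signs, regularity or symmetry. We prove that at every temperature
there are finitely many extremal Gibbs measures, that all of them are periodic,
and that any two of them satisfy a Thouless inequality with the optimal constant.
The logarithm of the largest possible number of phases grows like $(\beta\la)^2$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent We study spin systems on $\Zz$ whose interaction is the sum of a short
range part and of a two-body tail with coupling $J(r)=O(r^{-2})$. The short range
part may contain external fields, many-body terms, or a Kac potential of any fixed
range. The tail may change sign and oscillate in any way. One example is the Kac
model with a $\la/r^2$ perturbation of Cassandro, Merola and Vares \cite{CMV}. By
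comparisons of energy and entropy in the spirit of Thouless \cite{T} and of Simon
and Sokal \cite{SS}, we describe the set of all Gibbs measures of such a system, at
every temperature. The extremal ones will be called \emph{phases}.

The exponent $2$ separates two very different regimes. If $\sum r|J(r)|<\infty$
there is only one phase \cite{Ru,BLP}, and Berbee \cite{Be} extended this to weak
inverse square tails. Slower decay allows phase transitions \cite{Dy}, a continuum
of phases \cite{FILS}, and non-periodic long range order \cite{EZ}. The borderline
case has been studied mostly for ferromagnets. There the transition exists
\cite{FS}, and it is discontinuous, because a non-zero magnetization $m$ obeys the
Thouless inequality $2\beta\la m^2\ge1$ \cite{AN,ACCN}; see also \cite{IN,DGT}. The
recent preprints \cite{Bh} and \cite{WLCY} obtain, respectively, equality at the
critical point and an extension to sparse ferromagnetic couplings. An Ising
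ferromagnet has at most two translation invariant phases \cite{Ra}. Finally, all
Gibbs measures are known to be translation invariant, or periodic, when $J$ is
regular enough; see \cite{FVV} and \cite[Chapter 9]{G}.

For a general interaction at the borderline, neither correlation inequalities nor
regularity of $J$ are available. To our knowledge it was not known whether such a
chain can have infinitely many phases, a quasicrystalline phase, or a pinned
interface. (The question of which long range interactions stabilize one-dimensional
non-periodic order at positive temperature is raised in \cite{EKM}.) Writing $\la$
for the upper limit of $r^2|J(r)|$, we show that for every inverse temperature
$\beta$ and every short range part:

\noindent a) There are at most $\exp(23\beta^2\la^2)$ phases, and every Gibbs
measure is periodic.

\noindent b) Any two phases satisfy a Thouless inequality with the optimal
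constant. In particular, coexistence never sets in continuously, and an
incommensurately oscillating tail never produces it.

\noindent c) Within the class considered, the bound in a) is optimal up to the
value of the constant.

The proof has two parts. The first treats the phases which occur in translation
invariant Gibbs measures: the Thouless inequality keeps them apart, in a seminorm
for which the possible magnetization profiles form a totally bounded set. The
second shows that there are no other phases. It is a multiscale estimate on the
free energy of a dislocation, that is, of the insertion of one period into the
chain. For irregular $J$ the energy of a dislocation is not uniformly bounded, so
the classical argument of \cite{BLP} does not apply, and we must use the entropy of
its position.

\section{The model}

\noindent The spins $\si_x$, $x\in\Zz$, take values in a compact metric space $S$
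with an a priori probability measure $\alpha$. We fix a continuous map $f$ from $S$
to the Euclidean unit ball of $\Rr^d$ and write $f_x=f(\si_x)$. The formal
Hamiltonian is
\begin{equation}\label{def:H}
H(\si)=\sum_{X}\Phi_X(\si)-\sum_{x<y}\langle f_x,J(y-x)f_y\rangle .
\end{equation}
Here $X$ runs over the finite non-empty subsets of $\Zz$, $\Phi_X$ is a continuous
function of the spins in $X$, the family $\Phi$ is translation invariant, and the
$J(r)$ are real $d\times d$ matrices. Our only assumptions are
\begin{equation}\label{hyp}
\|\Phi\|:=\sum_{X:\,\min X=0}(1+\operatorname{diam}X)\|\Phi_X\|_\infty<\infty,
\qquad
\la:=\limsup_{r\to\infty}r^2\|J(r)\|<\infty ,
\end{equation}
where matrices carry the Hilbert--Schmidt norm. For finite $S$, taking as $f(s)$
the indicator vector of $s$, this covers every translation invariant pair potential
which is $O(r^{-2})$. The model of \cite{CMV} has $S=\{-1,1\}$, $f(s)=s$, and
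$J(r)=\la/r^2$ beyond the Kac range.

Let $\cG$ be the set of Gibbs (DLR) measures at inverse temperature $\beta>0$, and
$\cE$ the set of its extreme points, the phases. We write
$(\theta\si)_x=\si_{x+1}$, and $\theta\mu$ for the law of $\theta\si$ under $\mu$.
A measure has period $p$ if $\theta^p\mu=\mu$.

\begin{thm}\label{thm:main}
Assume \eqref{hyp} and let $\beta>0$.

\noindent a) The number of phases is at most $\exp(23\beta^2\la^2)$, and all Gibbs
measures have a common period $p\ge1$.

\noindent b) If $\mu\ne\nu$ are phases and $\Delta_x=\mu(f_x)-\nu(f_x)$, then
\begin{equation}\label{eq:thouless}
\liminf_{L\to\infty}\ \frac{\beta}{\ln L}\sum_{r=1}^{L}\frac rp\sum_{x=0}^{p-1}
\langle\Delta_x,J(r)\Delta_{x+r}\rangle\ \ge\ 2 .
\end{equation}
\end{thm}

\noindent{\bf Remark.} For the plus and minus phases of an Ising ferromagnet with
$r^2J(r)\to\la$, \eqref{eq:thouless} reads $2\beta\la m^2\ge1$. By \cite{IN}, the
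constant $2$ cannot be improved.

\smallskip
The bound in a) does not involve $S$, $d$ or $\Phi$. Its order is the right one:

\begin{thm}\label{thm:lower}
For every integer $m\ge1$ there is a system \eqref{def:H}, with $S$ finite, $\Phi$
nearest neighbor and $\beta^2\la^2=512m$, which has at least
$2^m\ge\exp(\beta^2\la^2/740)$ phases.
\end{thm}

\begin{corol}\label{cor}
a) Distinct phases satisfy $\beta\la\max_x|\Delta_x|^2\ge2$. For fixed
$S,\alpha,f,J$, the set of pairs $(\beta,\Phi)$ with more than one phase is closed.

\noindent b) Let $d=1$ and $r^2J(r)\to\la>0$. Then all Gibbs measures are
translation invariant, the magnetizations $\mu(f_0)$ of distinct phases differ by
at least $\sqrt{2/(\beta\la)}$, and there are at most $1+\sqrt{2\beta\la}$ phases.

\noindent c) If $\sum_{r\le L}rJ(r)z^r=o(\ln L)$ for every root of unity $z$, the
Gibbs measure is unique for all $\beta$ and $\Phi$. This applies to
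$J(r)=\la\cos(kr+k_0)/r^2$ with $k/\pi$ irrational.
\end{corol}

Part b) applies, uniformly in the Kac range, to the model of \cite{CMV} and to all
its translation invariant finite range modifications, ferromagnetic or not.

In section \ref{sec:stat} we state two propositions, one on domain walls and one on
dislocations. Section \ref{sec:main} derives Theorem \ref{thm:main} and Corollary
\ref{cor} from them. The propositions are proven in sections \ref{sec:wall} and
\ref{sec:disl}, the second one using two estimates which are established in section
\ref{sec:basic}. Theorem \ref{thm:lower} is proven in appendix \ref{app:lower}.

\section{Stationary families of phases}\label{sec:stat}

\noindent{\bf Notation.} We absorb $\beta$ in $\Phi$ and $J$, so that $\beta=1$.
Constants denoted by $K$, or implicit in $O(\cdot)$, depend only on $\|\Phi\|$ and
$\sup_r r^2\|J(r)\|$, and may vary from line to line. We often use that, for all
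$x$ and all $\ell\ge1$,
\begin{equation}\label{eq:tails}
\sum_{X:\,\min X<x\le\max X}\|\Phi_X\|_\infty\le K,\qquad
\sum_{r>\ell}\|J(r)\|\le\frac K\ell,\qquad
\sum_{r>\ell}\|J(r)\|^2\le\frac K{\ell^3}.
\end{equation}

We need the following standard facts \cite[Chapters 4 and 7]{G}. The set $\cG$ is
non-empty, convex, $\theta$-invariant, and compact and metrizable in the weak
topology; hence $\cE$ is Polish. Distinct phases are mutually singular. In a phase,
the covariance of $\varphi$ and $\varphi'\circ\theta^r$ tends to zero as
$|r|\to\infty$, for all bounded local $\varphi,\varphi'$. Each $\mu\in\cG$ is the
barycenter of a unique probability measure on $\cE$, which is therefore
$\theta$-invariant when $\mu$ is.

Since we do not know yet that phases are periodic, we state the Thouless inequality
for stationary random pairs of phases.

\begin{prop}\label{prop:wall}
Let $Q$ be a probability measure on $\cE\times\cE$, invariant and ergodic under
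$\theta\times\theta$, with $Q(\mu\ne\nu)=1$. With $\Delta_x=\mu(f_x)-\nu(f_x)$,
\[
\liminf_{L\to\infty}\frac1{\ln L}\sum_{r=1}^L
r\,\Ee_Q\langle\Delta_0,J(r)\Delta_r\rangle\ge2 .
\]
\end{prop}

\begin{prop}\label{prop:disl}
Suppose that there are finitely many phases $\mu_1,\dots,\mu_N$ of period $p$ such
that every translation invariant Gibbs measure is a convex combination of them.
Then every phase has period $p$.
\end{prop}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{lemma}\label{lem:count}
The support of a $\theta$-invariant probability measure $P$ on $\cE$ has at most
$\exp(23\la^2)$ points.
\end{lemma}

\begin{proof}
Suppose that the support contains $N\ge2$ points. Then $P^{\otimes N}$ charges the
invariant set of $N$-tuples $(\mu^1,\dots,\mu^N)$ of distinct phases. Let $Q$ be an
ergodic component of $P^{\otimes N}$ carried by this set, and $\mathsf U$ the
unitary operator of the diagonal shift on $L^2(Q)$. Its eigenvalues form a
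countable set $\Gamma$ and, by ergodicity, are simple. Let $\mathsf e_z$,
$z\in\Gamma$, be normalized eigenfunctions. We expand
\[
\mu^i(f_0)=\sum_{z\in\Gamma}c^i_z\,\mathsf e_z+\tilde m^i,\qquad
c^i_z\in\Cc^d,\qquad \sum_z|c^i_z|^2\le1,
\]
where the components of $\tilde m^i$ are orthogonal to all eigenfunctions. Fix
$i\ne j$ and put $c_z=c^i_z-c^j_z$, $\tilde m=\tilde m^i-\tilde m^j$. For the pair
$(\mu^i,\mu^j)$ we have $\Delta_r=\mathsf U^r\Delta_0$. Thus, with the scalar
product antilinear in its first argument,
\[
\Ee_Q\langle\Delta_0,J(r)\Delta_r\rangle
=\sum_{z}z^r\langle c_z,J(r)c_z\rangle
+\Ee_Q\langle\tilde m,J(r)\mathsf U^r\tilde m\rangle .
\]
The spectral measures of the components of $\tilde m$ have no atoms. By Wiener's
lemma, the last term is bounded by $r^{-2}$ times a non-negative sequence whose
Ces\`aro means, and hence logarithmic means, tend to zero.

The matrices $W_L(z)=(\ln L)^{-1}\sum_{r\le L}rJ(r)z^r$ are uniformly bounded for
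$L\ge2$. Choose a sequence of values of $L$ along which $W_L(z)\to W(z)$ for all
$z\in\Gamma$. Proposition \ref{prop:wall} and dominated convergence give
\begin{equation}\label{eq:sep}
\langle c^i-c^j,A(c^i-c^j)\rangle\ge2\quad(i\ne j),\qquad
A:=\bigoplus_{z\in\Gamma}\frac{W(z)+W(z)^*}2 ,
\end{equation}
where $c^i=(c^i_z)_z$ lies in the unit ball of $\ell^2(\Gamma;\Cc^d)$.

The sequences $(z^r)_r$ are asymptotically orthonormal for the weights
$(r\ln L)^{-1}$, $r\le L$. So, for finite $\Gamma'\subset\Gamma$ and along the
chosen sequence,
\[
0\le\limsup\frac1{\ln L}\sum_{r\le L}\frac1r
\Big\|r^2J(r)-\sum_{z\in\Gamma'}W(z)\bar z^{\,r}\Big\|^2
\le\la^2-\sum_{z\in\Gamma'}\|W(z)\|^2 .
\]
Hence the self-adjoint operator $A$ has Hilbert--Schmidt norm at most $\la$.

Let $a_1,\dots,a_D$ be the eigenvalues of $A$ larger than $1/4$, with orthonormal
eigenvectors $v_1,\dots,v_D$. The remaining eigenvalues contribute at most $1$ to
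\eqref{eq:sep}. Therefore the $N$ points
$(\sqrt{a_k}\langle v_k,c^i\rangle)_{k\le D}$ of $\Cc^D$ are at mutual distance at
least $1$. They belong to the ellipsoid $\{\sum_k|y_k|^2/a_k\le1\}$, which contains
the ball of radius $1/2$. The open balls of radius $1/2$ around them are disjoint
and lie in the doubled ellipsoid. Comparing volumes, and using
$\ln(16a)\le23a^2$ for $a\ge1/4$, we get
\[
N\le\prod_{k\le D}16a_k\le\exp(23\la^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Any finite set of periodic phases is contained in the support of an invariant $P$.
So there are at most $\exp(23\la^2)$ periodic phases; let $p$ be a common period.
The support of any invariant $P$ is finite and invariant, hence made of periodic
phases. Thus every translation invariant Gibbs measure is a convex combination of
periodic phases. By Proposition \ref{prop:disl} there are no other phases, and a)
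follows. For b), apply Proposition \ref{prop:wall} to the uniform measure on the
orbit of $(\mu,\nu)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim in a) is immediate from \eqref{eq:thouless}. Let
$(\beta_n,\Phi_n)\to(\beta,\Phi)$, with phases $\mu_n\ne\nu_n$. After a
translation, $\beta_n\la|\mu_n(f_0)-\nu_n(f_0)|^2\ge2$. The finite volume Gibbs
kernels converge uniformly, so a limit point of $(\mu_n,\nu_n)$ is a pair of
distinct Gibbs measures for $(\beta,\Phi)$.

In case b), the left side of \eqref{eq:thouless} is
$\beta\la(p^{-1}\sum_{x=0}^{p-1}\Delta_x)^2$. It vanishes for $\nu=\theta\mu$, so
$\theta\mu=\mu$. The gap follows, and so does the count, since magnetizations lie
in $[-1,1]$. In case c), expand the periodic sequence $\Delta$ in a finite Fourier
series: the left side of \eqref{eq:thouless} vanishes for every pair of phases.
\end{proof}

\section{Proof of Proposition \ref{prop:wall}}\label{sec:wall}

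\noindent We insert a droplet of each phase in the other one. Treating the two
insertions together makes the bulk free energies cancel, and replaces the spin flip
symmetry used in \cite{SS}. For a finite interval $\La$, with subscripts denoting
marginals, let
\[
\mu^\La=\nu_\La\otimes\mu_{\La^c},\qquad \nu^\La=\mu_\La\otimes\nu_{\La^c}.
\]
We take $\La=[a,a')$, with $a$ uniform in $[-2L,-L)$ and $a'$ uniform in $[L,2L)$,
independent of each other and of $(\mu,\nu)$. We write $\Ee$ for the average over
$(\mu,\nu,\La)$, and $\Ent(\cdot|\cdot)$ for relative entropy.

\subsection{Energy}
Let $H_\La$ be the sum of the terms of \eqref{def:H} contained in $\La$, and
$W_\La$ the sum of those which meet both $\La$ and $\La^c$. By the DLR equations,
$\mu$ has density $e^{-H_\La-W_\La}/Z_\La$ with respect to
$\alpha^\La\otimes\mu_{\La^c}$, where $Z_\La$ depends on the spins outside $\La$.
Put $F(\mu)=\Ent(\mu_\La|\alpha^\La)+\mu(H_\La)$, a finite number. Then
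\[
\Ent(\mu^\La|\mu)=F(\nu)+\mu^\La(W_\La)+\mu(\ln Z_\La).
\]
The inequality
$\Ent(\mu|\alpha^\La\otimes\mu_{\La^c})\ge\Ent(\mu_\La|\alpha^\La)$ says that
$\mu(\ln Z_\La)\le-F(\mu)-\mu(W_\La)$. Exchanging $\mu$ and $\nu$ and adding,
\[
\Ent(\mu^\La|\mu)+\Ent(\nu^\La|\nu)\le(\mu^\La+\nu^\La-\mu-\nu)(W_\La).
\]
On the right, $\Phi$ contributes $O(1)$. A pair $x<y$ with exactly one point in
$\La$ contributes $\langle\Delta_x,J(y-x)\Delta_y\rangle$, plus the covariance
matrices of $f_x,f_y$ under $\mu$ and under $\nu$, paired with $J(y-x)$. By
stationarity and dominated convergence, the $Q$-average of these covariance terms
is $o((y-x)^{-2})$. There are $2\min(r,|\La|)$ such pairs at distance $r$, and
$2L\le|\La|\le4L$. Hence
\begin{equation}\label{eq:energy}
\Ee\big[\Ent(\mu^\La|\mu)+\Ent(\nu^\La|\nu)\big]
\le2\sum_{r\le L}r\,\Ee_Q\langle\Delta_0,J(r)\Delta_r\rangle+o(\ln L).
\end{equation}

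\subsection{Entropy}
We show that the endpoints of the droplet can be read from the configuration.
Countably many continuous local functions separate measures, so one of them,
$\varphi$, has $\kappa:=\frac12\Ee_Q(\nu(\varphi)-\mu(\varphi))^2>0$. With
$\varphi_x=\varphi\circ\theta^x$, set
\[
\xi_x=\big(\nu(\varphi_x)-\mu(\varphi_x)\big)
\Big(\varphi_x(\si)-\frac{\mu(\varphi_x)+\nu(\varphi_x)}2\Big).
\]
Under $Q(d\mu,d\nu)\nu(d\si)$ this sequence is stationary. It is the sum of
$\frac12(\nu(\varphi_x)-\mu(\varphi_x))^2$ and of a centered stationary sequence
whose correlations tend to zero. As $Q$ is ergodic, its forward and backward
Birkhoff averages converge almost surely to $\kappa$. Under
$Q(d\mu,d\nu)\mu(d\si)$ they converge to $-\kappa$.

Given an integer $R$, let $B$ be the set of $(\mu,\nu,\La,\si)$ such that, for all
$R\le n\le L$, the sums of $\xi$ over $[a,a+n)$ and $[a'-n,a')$ are positive, and
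the sums over $[a-n,a)$ and $[a',a'+n)$ are negative. Let $P_1$ and $P_0$ be the
joint laws of $(\mu,\nu,\La,\si)$ when $\si$ is drawn from $\mu^\La$ and from $\mu$
respectively.

Under $P_1$, each of these sums differs by a bounded amount, depending on the range
of $\varphi$, from the same sum for a sample of $\nu$ or of $\mu$. So, given
$\eps>0$, we can fix $R$ such that $P_1(B)\ge1-\eps$ for all large $L$.

On the other hand, fix $(\mu,\nu,\si)$. If two intervals satisfying $B$ had left
endpoints $a_1$ and $a_2\ge a_1+R$, the sum over $[a_1,a_2)$ would be both positive
and negative. The same holds for right endpoints. Hence $P_0(B)\le(R/L)^2$, and
\[
\Ee\,\Ent(\mu^\La|\mu)=\Ent(P_1|P_0)\ge P_1(B)\ln\frac1{P_0(B)}-\ln2
\ge2(1-\eps)\ln\frac LR-\ln2 .
\]
The same argument bounds $\Ee\,\Ent(\nu^\La|\nu)$. Thus the left side of
\eqref{eq:energy} is at least $(4-o(1))\ln L$, which proves the proposition.\qed

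\section{Proof of Proposition \ref{prop:disl}}\label{sec:disl}

\noindent To translate a long stretch of a configuration by $p$, we insert $p$
sites in a gap on one side of it and remove $p$ sites from a gap on the other side.
We show that the weight of this operation does not tend to zero as the gaps grow.

\subsection{Blocks and dislocations}
A \emph{word} is a finite sequence of spins, and $H(w)$ is the sum of the terms of
\eqref{def:H} contained in an interval carrying the word $w$. For words $U,V$ let
\[
Z_q(U,V)=\int_{S^q}e^{-H(UtV)}\,\alpha^{q}(dt),
\]
and let $D_q(U,V)$ be the part of $H(UtV)$ made of the $J$-terms joining a site of
$U$ to a site of $V$. It depends on $t$ only through its length $q$.

Let $b\ge2$ and $\ell_0\ge2p$ be integers, $\ell_k=(4b)^k\ell_0$, and $L=\ell_n$,
where $n$ will tend to infinity. For $k\le n$, a \emph{$k$-block} is an interval
$I=[a,a+\ell_k)$. Its \emph{twin} is $I'=I+6L$, its \emph{neighborhood} is
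$\hat I=[a-\ell_k,a+2\ell_k)$, and $\cF_I$ is the $\sigma$-algebra of the spins
outside $I\cup I'$. If $k\ge1$, its \emph{children} are the $(k-1)$-blocks
\[
I_j=[a_j,a_j+\ell_{k-1}),\qquad a_j=a+(4j-3)\ell_{k-1},\qquad j=1,\dots,b .
\]
For four words of length $\ell$ we set
\begin{equation}\label{def:R}
R^\pm_\ell(u,v,u',v')=
\frac{Z_{\ell\pm p}(u,v)\,Z_{\ell\mp p}(u',v')}{Z_\ell(u,v)\,Z_\ell(u',v')}.
\end{equation}

\begin{defin}[weights]
For a block $I$ of length $\ell$, let $\rho^\pm(I)=R_\ell^\pm(u,v,u',v')$, where
$u,v$ are the words of length $\ell$ just to the left and to the right of $I$, and
$u',v'$ are those next to $I'$. Let $\rho(I)=\rho^+(I)+\rho^-(I)$.
\end{defin}

\begin{defin}[good children]
Let $I_j$ be a child of $I$, of length $\ell$, and let $U,V$ be the words on the
two components of $\hat I\setminus I_j$. The child is \emph{good} if
$|D_{\ell\pm p}(U,V)-D_\ell(U,V)|\le1$ for both signs, and the same holds for $I_j'$
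inside $\hat I'$.
\end{defin}

Both $\rho(I_j)$ and the event that $I_j$ is good are $\cF_{I_j}$-measurable. To
control this event we use, for an integer $h\ge1$, the local functions
\begin{equation}\label{def:tau}
g_y=f_{y+p}-f_y,\qquad
\tau_y=\frac1h\max_{|z|=1}\Big|\sum_{i=0}^{h-1}g_{y+i}z^i\Big| .
\end{equation}
The first two of the following lemmas are proven in section \ref{sec:basic}, the
third in appendix \ref{app:vdc}.

\begin{lemma}\label{lem:rec}
There is $b$ such that, for every $\ell_0\ge2p$, there is $c>0$ independent of $n$
with the following property. The function $\psi(I)=\min\{\rho(I),c\}$ equals $c$ on
$0$-blocks, and for all $\nu\in\cG$ and all $k$-blocks with $k\ge1$,
\begin{equation}\label{eq:rec}
\psi(I)\ge\frac1b\sum_{j=1}^b
\nu\big(\psi(I_j)\Ii_{\{I_j\text{ good}\}}\,\big|\,\cF_I\big).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:good}
Given $b$, there is $\eps>0$ such that, for every $h$ and all $\ell_0$ large enough
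(depending on $h$ and $p$), all children of a block $I$ are good whenever the
averages of $\tau_y$ over $\hat I$ and over $\hat I'$ are at most $\eps$.
\end{lemma}

\begin{lemma}\label{lem:vdc}
If $\mu$ is a phase of period $p$, then $\mu(\tau_0)\to0$ as $h\to\infty$.
\end{lemma}

\subsection{Conclusion of the proof}
We choose in turn $b$ and $\eps$ as in the lemmas, then $h$ such that
$\mu_i(\tau_0)<\eps/80$ for all $i\le N$, then $\ell_0$, and finally $c$. Let $\nu$
be any phase.

Take $I=[a,a+L)$ with $a$ uniform in $[-4L,-3L)$. Pick a child of $I$ uniformly at
random, then a child of this child, and so on down to a $0$-block, whose left
endpoint we call $x$. At each step, the goodness of the blocks already chosen is
measurable with respect to the $\sigma$-algebra of the current block. So
\eqref{eq:rec} can be iterated, and gives
\begin{equation}\label{eq:iter}
\frac1L\sum_a\nu(\psi(I))\ge c\ \mathrm{Prob}(\text{all chosen children are good}).
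\end{equation}
If one of them is not good, then by Lemma \ref{lem:good} one of the points $x$,
$x+6L$ belongs to a subinterval of $[-5L,5L)$ on which the average of $\tau$
exceeds $\eps$. By the Hardy--Littlewood maximal inequality, at most
$2\eps^{-1}\sum_{-5L\le y<5L}\tau_y$ sites have this property. For a fixed sequence
of choices of children, $x$ is uniform on $L$ sites. So the probability that some
chosen child is not good is at most
\[
\frac{40}{\eps}\,\nu_L(\tau_0),\qquad
\nu_L=\frac1{10L}\sum_{-5L\le y<5L}\theta^y\nu .
\]
The limit points of $\nu_L$ are translation invariant Gibbs measures, and $\tau_0$
is continuous. By the choice of $h$, this bound is less than $1/2$ for large $n$.
Then \eqref{eq:iter} provides an $a$ for which $\nu(\psi(I))\ge c/2$.

The interval $\La=[a,a+7L)$ consists of $I$, a middle part containing $[-2L,2L)$,
and $I'$. For $\eta\in\{0,\pm1\}$, cut the configuration in $\La$ into words
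$t,w,t'$ of lengths $L+\eta p$, $5L$, $L-\eta p$. Let $u,v'$ be the words of length
$L$ just to the left and to the right of $\La$, and $v,u'$ the first and the last
$L$ letters of $w$. The sum of the terms of \eqref{def:H} which meet $\La$ equals
\[
H(w)+[H(utv)-H(u)-H(v)]+[H(u't'v')-H(u')-H(v')]+O(1).
\]
This follows from \eqref{eq:tails}: each $\Phi$-term added or omitted crosses an
end of $t$ or $t'$, and each such $J$-term joins one of these words to a site at
distance at least $L/2$ from it. We now integrate over $t$ and $t'$. Given the
spins outside $\La$, the law of $w$ for $\eta=\pm1$ has density
$e^{O(1)}\rho^\pm(I)$ with respect to its law for $\eta=0$. Hence, for every event
$A$ depending on the spins in $[-2L,2L)$,
\[
\theta^p\nu(A)+\theta^{-p}\nu(A)\ge K^{-1}\nu(\Ii_A\psi(I))
\ge K^{-1}c\,\big(\tfrac12-\nu(A^c)\big).
\]
The inequality between the outer members does not involve $n$. So it holds for all
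local events and, by approximation, for all events. If $\theta^p\nu\ne\nu$, then
$\nu$ is singular with respect to both phases $\theta^{\pm p}\nu$, and there is an
$A$ with $\nu(A)=1$ for which the left side vanishes. This is a contradiction.\qed

\section{Basic estimates}\label{sec:basic}

\noindent In this section $I=[a,a+\ell_k)$ is a $k$-block with $k\ge1$, and
$\ell=\ell_{k-1}$. Constants $K_b$ may depend on $b$. It is essential that $K$ and
$O(1)$ do not.

\medskip
\centerline{\em The first basic estimate}
\medskip

The form of \eqref{eq:rec} is inspired by the recursion for crossing probabilities
in \cite{DGT}. A dislocation can be placed in any of the $b$ children. If
dislocations of both signs are rare in all children, these $b$ possibilities can be
told apart and their weights add up. Otherwise $\rho(I)$ is already large.

\begin{lemma}\label{lem:gap}
Let $U,V$ be words of length at least $\ell$, $u$ the last $\ell$ letters of $U$,
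and $v$ the first $\ell$ letters of $V$. For $q,q'\in[\ell/2,2\ell]$,
\[
\frac{Z_{q'}(U,V)}{Z_q(U,V)}=\frac{Z_{q'}(u,v)}{Z_q(u,v)}\,
\exp\{D_q(U,V)-D_{q'}(U,V)+O(1)\}.
\]
\end{lemma}

\begin{proof}
For $t$ of length $q$ we have
\[
H(UtV)-H(U)-H(V)-D_q(U,V)=H(utv)-H(u)-H(v)+O(1).
\]
Indeed, the two sides differ by $\Phi$-terms crossing an end of $t$, by $D_q(u,v)$,
and by $J$-terms joining $t$ to sites at distance more than $\ell$ from it. All
three are $O(1)$ by \eqref{eq:tails}. Exponentiate, integrate over $t$, do the same
for $q'$, and divide.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rec}]
Fix the words $u,v,u',v'$ of length $\ell_k$ next to $I$ and $I'$. For
$\eta\in\{0,\pm1\}$, let $M^\eta$ be the measure on pairs of words $(s,s')$, of
lengths $\ell_k+\eta p$ and $\ell_k-\eta p$, with density
\[
\frac{e^{-H(usv)-H(u's'v')}}{Z_{\ell_k}(u,v)\,Z_{\ell_k}(u',v')}.
\]
Then $M^\pm$ has total mass $\rho^\pm(I)$, and $M^0$ is a probability measure on
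the spins in $I\cup I'$. By the DLR equations and \eqref{eq:tails},
\begin{equation}\label{eq:dlr}
\nu(\,\cdot\,|\cF_I)\le K M^0 .
\end{equation}

Number the letters of both $s$ and $s'$ starting from $a$. For
$\zeta\in\{0,\pm1\}$, remove from $s$ the $\ell+\zeta p$ letters starting at $a_j$,
and from $s'$ the $\ell-\zeta p$ letters starting at $a_j$. What remains of $usv$
and $u's'v'$ is four words $(U,V,U',V')$, which we call the
\emph{$(j,\zeta)$-frame}. Under $M^\eta$, the lengths of these words depend only on
$j$ and $\eta-\zeta$, and their marginal density is
\[
Z_{\ell+\zeta p}(U,V)\,Z_{\ell-\zeta p}(U',V')
\]
times a constant independent of $j,\eta,\zeta$. For a frame, let $R^+$ denote
\eqref{def:R} evaluated on the four words of length $\ell$ next to the two holes.
Since $|D_q(U,V)|\le K_b$ for $q\ge\ell/2$, and likewise for $U',V'$, Lemma
\ref{lem:gap} gives:

\smallskip
\noindent (i) The marginal of the $(j,+)$-frame under $M^+$, relative to that of
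the $(j,0)$-frame under $M^0$, has density at least $K_b^{-1}R^+$. The density is
at least $K^{-1}R^+$ on the frames for which $I_j$ is good. Here
$R^+=\rho^+(I_j)$.

\noindent (ii) The marginal of the $(j,0)$-frame under $M^-$, relative to that of
the $(j,+)$-frame under $M^0$, has density at least $K_b^{-1}/R^+$.
\smallskip

Let $T^+_j$ be the event that the $(j,+)$-frame has $R^+<1$. It is defined under
both $M^0$ and $M^+$. From (i) and (ii) respectively,
\begin{equation}\label{eq:soft}
M^0(\rho^+(I_j)\ge1)\le K_b\,\rho^+(I),\qquad M^0(T_j^+)\le K_b\,\rho^-(I).
\end{equation}
Define $T_j^-$ by reversing all signs; \eqref{eq:soft} holds with signs reversed as
well. Hence
\begin{equation}\label{eq:Y}
M^0(Y)\le K_b\,\rho(I),\qquad
Y:=\bigcup_{j}\bigcup_{\pm}\big(\{\rho^\pm(I_j)\ge1\}\cup T_j^\pm\big).
\end{equation}

Now consider, under $M^+$, the disjoint events
$T_j^+\setminus\bigcup_{i<j}T_i^+$. For $i<j$, the event $T_i^+$ involves only
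letters with index less than $a_i+2\ell+p<a_j$. So the $j$-th of these events is a
function of the $(j,+)$-frame. The same function of the $(j,0)$-frame under $M^0$
is the event $\{\rho^+(I_j)<1\}\setminus\bigcup_{i<j}T_i^+$, which contains $Y^c$.
Using (i) and summing over $j$,
\[
\rho^+(I)\ge K^{-1}\sum_{j=1}^b
M^0\big(\rho^+(I_j)\Ii_{\{I_j\text{ good}\}}\Ii_{Y^c}\big).
\]
The same holds for $\rho^-$. We bound $\psi(I_j)$ by $c$ on $Y$ and by $\rho(I_j)$
on $Y^c$. Together with \eqref{eq:dlr} and \eqref{eq:Y}, this shows that the right
side of \eqref{eq:rec} is at most
\[
\big(cK_b+K/b\big)\rho(I).
\]
Choose $b\ge2K$ and then $c\le1/(2K_b)$. The right side of \eqref{eq:rec} is then
at most $\rho(I)$. It is also at most $c$, which proves \eqref{eq:rec}. Finally, on
$0$-blocks $\rho$ is bounded below by a positive constant depending on $\ell_0$,
and we take $c$ smaller than this constant.
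\end{proof}

\medskip
\centerline{\em The second basic estimate}

\begin{proof}[Proof of Lemma \ref{lem:good}]
We identify $U,V$ with the two components of $\hat I\setminus I_j$, so that
\[
D_{\ell+\eta p}(U,V)=-\sum_{x\in U,\,y\in V}\langle f_x,J(y-x+\eta p)f_y\rangle .
\]
Let $\eta\in\{0,1\}$ and $\tilde J(r)=J(r+\eta p)\Ii_{\{r>\ell\}}$. A single value
of $y$ contributes $O(1/\ell)$ to such a sum. Shifting $y$ by $p$ therefore gives
\[
D_{\ell+\eta p}(U,V)-D_{\ell+(\eta-1)p}(U,V)
=\sum_{x\in U,\,y\in V}\langle f_x,\tilde J(y-x)g_y\rangle+O(p/\ell).
\]
We replace $\Ii_V(y)$ by $h^{-1}\sum_{t\in V}\Ii_{[t,t+h)}(y)$. This affects at
most $2h$ values of $y$, and the error is $O(h/\ell)$. For each $t$, the sequence
$x\mapsto\sum_{t\le y<t+h}\tilde J(y-x)g_y$ is a convolution. By Parseval's
identity, \eqref{def:tau} and \eqref{eq:tails}, its $\ell^2$ norm is at most
\[
\Big(\sum_r\|\tilde J(r)\|^2\Big)^{1/2}h\,\tau_t\le K\ell^{-3/2}h\,\tau_t .
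\]
Since $|U|\le|\hat I|=12b\ell$, the Cauchy--Schwarz inequality in $x$ yields
\[
|D_{\ell\pm p}(U,V)-D_\ell(U,V)|
\le K\,\frac{p+h}{\ell_0}+\frac{K_b}{|\hat I|}\sum_{t\in\hat I}\tau_t .
\]
The same bound holds for the twin. Take $\eps=1/(2K_b)$ and $\ell_0\ge2K(p+h)$.
\end{proof}

\section{Final comments}

\noindent The exponent $2$ in \eqref{hyp} cannot be lowered. For $J(r)=r^{-s}$ with
$1<s<2$, the plane rotator breaks its rotation symmetry at low temperature
\cite{FILS}, and so has a continuum of phases.

\medskip
\noindent In Theorem \ref{thm:lower} the dimension $d$ grows with $\beta\la$. For
Ising spins, a coupling supported on the multiples of $k$ splits the chain into $k$
independent copies. By \cite{FS} this gives $2^k$ phases with $\beta\la$ of order
$k^2$. We do not know the optimal bound for fixed $d$. Nor do we know whether
finiteness survives without translation invariance of the interaction, which both
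parts of the proof use.

\medskip
\noindent Our results restrict coexistence but do not locate it. In particular they
do not determine the critical temperature of the Kac model of \cite{CMV}.

\appendix

\section{Proof of Lemma \ref{lem:vdc}}\label{app:vdc}

\noindent This is the van der Corput argument behind the uniform Wiener--Wintner
theorem \cite{Bo}. For $1\le R\le h$ and $|z|=1$,
\[
\sum_{y=0}^{h-1}g_yz^y
=\sum_{y=0}^{h-1}\frac1R\sum_{i=0}^{R-1}g_{y+i}z^{y+i}+O(R).
\]
By the Cauchy--Schwarz inequality,
\[
\tau_0^2\le\frac1{R^2}\sum_{i,j=0}^{R-1}
\Big|\frac1h\sum_{y=0}^{h-1}\langle g_{y+i},g_{y+j}\rangle\Big|+O(R/h).
\]
The phase $\mu$ is mixing under $\theta^p$. So, as $h\to\infty$, the inner average
tends in $L^1(\mu)$ to $C(j-i)$, where
$C(r)=p^{-1}\sum_{y=0}^{p-1}\mu(\langle g_y,g_{y+r}\rangle)$. Since $\mu(g_y)=0$,
we have $C(r)\to0$ as $|r|\to\infty$. Let $h\to\infty$ and then $R\to\infty$.\qed

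\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

\noindent\emph{The system.} Let $S$ be the group $(\Zz/2\Zz)^m$ with uniform
$\alpha$, and let $d=8m$. There are characters
$\chi_1,\dots,\chi_d\colon S\to\{-1,1\}$ such that each $s\ne0$ has $\chi_k(s)=-1$
for at least $d/4$ indices $k$. Indeed, for independent uniform characters,
Hoeffding's inequality bounds the probability of failure by $2^me^{-d/8}<1$. We
take $\beta=1$ and
\[
f=d^{-1/2}(\chi_1,\dots,\chi_d),\qquad J(r)=8r^{-2}\,\mathrm{Id},\qquad
\Phi_{\{x,x+1\}}=-J_0\Ii_{\{\si_x=\si_{x+1}\}},
\]
with $J_0$ large, depending on $m$. Then $\la^2=64d=512m$. Adding the same element
of $S$ to all spins is a symmetry.

\medskip
\noindent\emph{Random constraints.} In a finite interval with free boundary
conditions we use a Fortuin--Kasteleyn type expansion \cite{ES}. Put
$j_r=8/(dr^2)$. Up to a constant, the Boltzmann weight is
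\[
\prod_{x<y}\prod_{k\le d}
\Big(1+(e^{2j_{y-x}}-1)\Ii_{\{\chi_k(\si_x)=\chi_k(\si_y)\}}\Big)
\prod_x\Big(1+(e^{J_0}-1)\Ii_{\{\si_x=\si_{x+1}\}}\Big).
\]
Expanding the products couples $\si$ with a random set of \emph{active}
constraints, all of which $\si$ satisfies. The weight of a set of constraints
contains the number of its solutions as a factor. The constraints are linear over
$\Zz/2\Zz$. So adding one of the first kind divides this number by at most $2$, and
adding one of the second kind by at most $2^m$. Since $(e^{2j}-1)/2\ge e^j-1$, the
active set stochastically dominates an independent family in which $(x,y,k)$ is
active with probability $1-e^{-j_{y-x}}$, and $\si_x=\si_{x+1}$ is active with a
probability tending to $1$ as $J_0\to\infty$.

\medskip
\noindent\emph{Renormalization.} We adapt to the independent family the block
argument for percolation of \cite{DGT}. Two sites of an interval $B$ are in the
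same \emph{class} if the active constraints inside $B$ force their spins to be
equal. Call $B$ \emph{$\delta$-rigid} if it has a class with at least $\delta|B|$
sites. Let $\pi(n,\delta)$ be the probability that an interval of length $2n$ is
not $\delta$-rigid. We claim that there is an integer $w_0=w_0(m)\ge2$ such that,
for $\delta\in[7/8,1]$ and $M\ge8w_0$,
\begin{equation}\label{eq:ren}
\pi(Mn,\delta-w_0/M)\le\tfrac1{100}\,\pi(n,\delta)+2M^2\pi(n,\delta)^2 .
\end{equation}

Cover $[0,2Mn)$ by the intervals $B_i=[(i-1)n,(i+1)n)$, $1\le i<2M$. The large
classes of two consecutive $\delta$-rigid intervals intersect. So a run of $t$
consecutive rigid intervals gives a class with at least $\delta nt$ sites. It
suffices to find a class coming from one or two runs with at least $2M-2w_0$
intervals in total.

The last term in \eqref{eq:ren} bounds the probability that two disjoint $B_i$ are
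non-rigid. Outside this event, either all $B_i$ are rigid, and we are done, or
there is a non-rigid $B_i$ such that all intervals other than $B_i,B_{i+1}$ are
rigid. Put $w=\min(i,2M-i)$. If $w\le w_0$, the longer of the two runs suffices. If
$w>w_0$, it suffices that the classes of the two runs merge.

For given $i$, condition on the constraints inside each of the disjoint intervals
$B_i$ and $B_{i\pm2t}$, $1\le t\le(w-1)/2$, assuming that $B_i$ is non-rigid and
the others are rigid. Summing over $x$ in the large classes on the left and $y$ in
those on the right,
\[
\sum_{x,y}\frac1{(y-x)^2}\ge\sum_{t,t'}\frac{(7n/4)^2}{4n^2(t+t'+1)^2}
\ge\frac34\ln w-C,
\]
where $C$ denotes absolute constants. Hence, for a given $s\ne0$, the probability
that none of these constraints $(x,y,k)$ with $\chi_k(s)=-1$ is active is at most
$Cw^{-3/2}$. If such a constraint is active, the spin values on the two runs cannot
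differ by $s$. If this happens for every $s\ne0$, the classes merge. The total
probability of failure of this kind is thus at most
$2\pi(n,\delta)\sum_{w>w_0}2^mCw^{-3/2}$. This proves \eqref{eq:ren} for $w_0$
large.

Let $M_k=2^{k+3}w_0$, $n_1=1$, $\delta_1=1$, $n_{k+1}=M_kn_k$ and
$\delta_{k+1}=\delta_k-w_0/M_k$, so that $\delta_k\ge7/8$. By \eqref{eq:ren}, the
numbers $y_k=M_k^2\pi(n_k,\delta_k)$ satisfy $y_{k+1}\le y_k/25+8y_k^2$. For $J_0$
large we have $y_1\le1/10$. Then $y_k\le1/10$ for all $k$, and
$\pi(n_k,7/8)\to0$.

\medskip
\noindent\emph{Conclusion.} Rigidity is an increasing event. So, under a Gibbs
measure obtained as a limit with free boundary conditions, the probability that one
spin value occupies at least $7/8$ of $[0,2n_k)$ tends to $1$. By Theorem
\ref{thm:main} this measure is a finite mixture of periodic phases, in each of
which the spin values have deterministic frequencies. Thus in some phase one value
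has frequency at least $7/8$. The $2^m$ images of this phase under the symmetry are
distinct phases.\qed

\end{document}
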